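\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{openproblem}[theorem]{Open Problem}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\defn}[1]{\emph{#1}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Nb}{\overline{\mathbb{N}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sd}{\mathbin{\triangle}}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\emp}{emp}
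\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

\title{Central Measures on Young Tableaux in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an ergodic central measure on infinite $d$-dimensional Young
tableaux is determined by the law of the endpoint of its promotion sliding
path, and we find all laws that occur. For $d=2$ this is a form of E.~Thoma's
theorem, and for $d\ge3$ it solves a problem of A.~Vershik. In particular,
every dimension has exactly one analogue of the Plancherel measure. We also
show that all these measures have limit shapes. The proof starts from the fact
that a sliding path leaves an order ideal at most once, and it uses no
representation theory.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Tableaux and Central Measures}
Let $\N=\{0,1,2,\ldots\}$, and order the \defn{cells} $x\in\N^d$
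coordinatewise. A \defn{diagram} is a finite order ideal of $\N^d$. A
\defn{tableau} is a finite or infinite sequence $\bc=(c_1,c_2,\ldots)$ of
distinct cells for which every \defn{shape} $\sh_k:=\{c_1,\ldots,c_k\}$ is a
diagram. An infinite tableau need not use every cell. We write $U_\Lambda$ for
the uniform measure on the tableaux of shape $\Lambda$.

A probability measure on infinite tableaux is \defn{central} if, for every
$k$, the law of $(c_1,\ldots,c_k)$ given $\sh_k$ is $U_{\sh_k}$. The extreme
points of the convex set of central measures are called \defn{ergodic}.
Convergence of measures on tableaux means convergence of the law of the first
$k$ cells, for every $k$. In the plane, the ergodic measures are classical.

\begin{theorem}[E.~Thoma~\cite{Tho}; A.~Vershik and S.~Kerov~\cite{VK81}]
\label{thm:thoma}
For $d=2$, the ergodic central measures are indexed by the pairs of weakly
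decreasing nonnegative sequences with total sum at most one. The two sequences
are the limiting proportions of cells in the rows and in the columns.
\end{theorem}

When both sequences vanish, one obtains the \defn{Plancherel measure}. The
known proofs of Theorem~\ref{thm:thoma} depend on symmetric functions, total
positivity, or characters of symmetric groups.

\subsection{Higher Dimensions and Descents}
For $d\ge3$ these tools are missing, as is the hook-length formula.
A.~Vershik~\cite{Ver21,Ver22} posed the problem of describing the central
measures in this case, and of finding the analogue of the Plancherel measure.
In~\cite{Ver22} he described the one-dimensional measures, whose diagrams grow
along lines. Central measures on general posets were studied by G.~Brightwell
and M.~Luczak~\cite{BL}, and V.~Duzhin and N.~Vasilyev~\cite{DV} simulated an
approximately central process for $d=3$. To our knowledge, neither the
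existence nor the uniqueness of a Plancherel measure was known for any $d\ge3$.

Given an order ideal $J$, call $k$ a \defn{$J$-descent} of $\bc$ if
$c_k\in J$, $c_{k+1}\notin J$, and $c_{k+1}$ covers $c_k$. A.~Schilling,
N.~Thi\'ery, G.~White, and N.~Williams~\cite[Section~5.2]{STWW} proved that a
uniform linear extension of a finite poset with $\hat0$ and $\hat1$ has on
average exactly one $J$-descent, for every nonempty proper ideal $J$. On
$\N^d$ this identity can fail, and it turns out to single out one measure.

\begin{theorem}
\label{thm:plancherel}
For every $d$, there is exactly one central measure under which, almost surely,
each hyperplane $\{x_i=j\}$ contains $o(k)$ of the first $k$ cells. It is
ergodic, and it is the limit of the uniform measures on tableaux of growing
cubes. It is also the only central measure for which the expected number of
$J$-descents is one for every nonempty proper order ideal $J\subset\N^d$.
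\end{theorem}

We obtain Theorem~\ref{thm:plancherel} from a classification of all central
measures.

\subsection{Sliding Paths and Frequencies}
The \defn{toggle} $\tau_k$ exchanges $c_k$ and $c_{k+1}$ if they are
incomparable, and otherwise does nothing. Let $X_k$ be the $k$th cell of
$\bc.\tau_1\tau_2\cdots\tau_{k-1}$. The sequence $X_1\le X_2\le\cdots$ is the
\defn{sliding path} of promotion. The identity of~\cite{STWW} holds because a
path traced by toggles crosses the boundary of $J$ exactly once. In $\N^d$ it
crosses at most once, and we record the crossings that fail to occur.

Let $\Nb=\N\cup\{\infty\}$, so that $\Nb^d$ is countable and compact. The
sliding path has an \defn{endpoint} $X_\infty\in\Nb^d$. For $\xi\in\Nb^d$, put
$S(\xi):=\{i\mid\xi_i=\infty\}$. Let $\Theta_d$ be the set of probability
measures $\alpha$ on $\Nb^d$ such that
\begin{equation}
\label{eq:simplex}
 \alpha(\N^d)=0,\qquad\text{and}\qquad
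 \alpha(\xi)\ge\alpha(\xi')\ \text{ if $\xi\le\xi'$ and $S(\xi)=S(\xi')$},
\end{equation}
with the topology of weak convergence. We write $\emp(\Lambda)$ for the uniform
probability measure on the cells of $\Lambda$.

\begin{theorem}
\label{thm:main}
There is a homeomorphism $\alpha\mapsto\P_\alpha$ from $\Theta_d$ onto the set
of ergodic central measures, with the following properties.
\begin{enumerate}
\item If $|\Lambda_n|\to\infty$, then $U_{\Lambda_n}\to\P_\alpha$ if and only
if $\emp(\Lambda_n)\to\alpha$.
\item Under $\P_\alpha$, we have $\emp(\sh_k)\to\alpha$ almost surely.
\item Under $\P_\alpha$, the endpoint $X_\infty$ has law $\alpha$.
\end{enumerate}
\end{theorem}

For $d=3$, the parameter consists of three monotone arrays of frequencies of
lines, three monotone sequences of frequencies of planes, and the remaining
mass $\alpha(\infty,\infty,\infty)$. For $d=2$, we obtain a new proof of
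Theorem~\ref{thm:thoma}. Property~(3) is known in that case, in a more precise
form, from work of D.~Romik and P.~\'Sniady~\cite{RS,Sni}.

\subsection{Limit Shapes}
The main step toward Theorem~\ref{thm:main} extends the limit shape theorem of
B.~Logan and L.~Shepp~\cite{LS} and A.~Vershik and S.~Kerov~\cite{VK77}. In
Section~\ref{sec:tension} we construct, in each dimension, a bounded region of
volume one whose complement in the positive orthant is convex. For each $\xi$,
we place a copy of the $|S(\xi)|$-dimensional region, dilated to volume
$\alpha(\xi)t$, in the flat given by the finite coordinates of $\xi$. The result
is a diagram $W_\alpha(t)$; see Definition~\ref{def:W}.

\begin{theorem}
\label{thm:shape}
Under $\P_\alpha$, we have $\E|\sh_k\sd W_\alpha(k)|=o(k)$.
\end{theorem}

In Section~\ref{sec:paths} we collect the consequences of the single crossing
and of the FKG inequality. We use them in Section~\ref{sec:slices} to show that
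slices near a coordinate hyperplane evolve almost independently. This reduces
Theorem~\ref{thm:shape} to the cells far from these hyperplanes, which we treat
in Section~\ref{sec:shapes} by a macroscopic refinement of the single crossing.
The classification follows in Section~\ref{sec:classification}.

The volume estimates of Section~\ref{sec:tension} follow the pattern of
variational principles for random surfaces~\cite{CKP,Shef}; see~\cite{Sun} for
planar tableaux. S.~Shlosman~\cite{Shl} described the planar limit shape by a
Wulff construction, and we use the same construction. Lemma~\ref{lem:master} is
modeled on the inequality of J.~D\'iaz and J.~Sa\'a~\cite{DS}.

\begin{openproblem}
Our construction gives no closed formulas. Is there one for the limit shape, or
for the transition probabilities of the Plancherel measure, when $d=3$?
\end{openproblem}

\section{Sliding paths and order polytopes}
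\label{sec:paths}

In this section, we adapt the path argument of~\cite{STWW} and pass to
continuous time. A related use of promotion appears in~\cite{EHS}. Throughout,
\defn{increasing} means weakly order-preserving, and $C$ denotes a constant
that depends only on $d$ unless stated otherwise.

\begin{proposition}
\label{prop:path}
Let the law of $\bc$ be $U_\Lambda$ or a central measure. Then $X_k$ has the
same law as $c_k$. For every order ideal $J$,
\[
 \P(c_k\in J)-\P(c_{k+1}\in J)=\P(X_k\in J,\ X_{k+1}\notin J)
 =\P(k\text{ is a $J$-descent}).
\]
\end{proposition}

\begin{proof}
Each $\tau_i$ permutes the tableaux of any shape with more than $i$ cells, so it
preserves the law of $\bc$. The tableau $\bc.\tau_1\cdots\tau_{k-1}$ has the
cells $X_k$ and $c_{k+1}$ in positions $k$ and $k+1$. If these are
incomparable, then $X_{k+1}=X_k$. Otherwise $X_{k+1}=c_{k+1}$, which covers
$X_k$. Hence the path never returns to $J$, and it leaves $J$ at step $k$
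exactly when $k$ is a $J$-descent of $\bc.\tau_1\cdots\tau_{k-1}$.
\end{proof}

\begin{example}
The diagram $\{0,e_1,e_2,e_3,e_1+e_2\}\subset\N^3$ has eight tableaux. The
sliding path of $(0,e_1,e_3,e_2,e_1+e_2)$ is $0,e_1,e_1,e_1,e_1+e_2$. For
$J=\{x_3=0\}$, the probabilities $\P(c_k\in J)$ are
$1,\frac34,\frac34,\frac34,\frac34$. Accordingly, two of the eight paths leave
$J$, both at the first step.
\end{example}

The \defn{order polytope} $\O(Q)$ of a finite poset $Q$ is the set of
increasing maps $Q\to[0,1]$. Let $T^Q$ be a uniform point of $\O(Q)$, and put
\[
 Q[r]:=\{x\in Q\mid T^Q(x)\le r\}\qquad(0<r\le1).
\]
Sorting the values of $T^Q$ gives a uniform linear extension and,
independently, the order statistics of $|Q|$ uniform variables~\cite{Sta}. So
$|Q[r]|$ is binomial with mean $r|Q|$. Given $Q[r]=\mu$, the restriction of
$T^Q/r$ to $\mu$ is uniform in $\O(\mu)$, and therefore $Q[r][r']$ has the law
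of $Q[rr']$.

\begin{corollary}
\label{cor:path}
For every diagram $\Lambda$ and order ideal $J$, we have
$\E|\Lambda[r]\cap J|\ge r|\Lambda\cap J|$.
\end{corollary}

\begin{proof}
By Proposition~\ref{prop:path}, $\P(c_k\in J)$ weakly decreases in $k$. Hence
$\E|\sh_k\cap J|\ge k|\Lambda\cap J|/|\Lambda|$. Now average over
$k=|\Lambda[r]|$.
\end{proof}

Since $\O(Q)$ is closed under pointwise minima and maxima, the FKG inequality
applies: bounded increasing functions of $T^Q$ are nonnegatively
correlated~\cite{KR}. Its use for linear extensions goes back to
L.~Shepp~\cite{Shep}. For random finite sets $A$ and $B$, let $\dist(A,B)$ be
the infimum of $\E|A\sd B|$ over all couplings. This is a metric on their laws.

\begin{lemma}
\label{lem:fkg}
Let $Q$ be a finite poset.
\begin{enumerate}
\item If $Q'$ is an ideal of $Q$, there is a coupling with $T^Q\le T^{Q'}$ on
$Q'$. If $Q'$ is the complement of an ideal, there is one with
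$T^Q\ge T^{Q'}$ on $Q'$.
\item Random diagrams satisfy
$\dist(\Lambda[r],\Lambda'[r])\le r\dist(\Lambda,\Lambda')$.
\item If $A\subseteq Q$ and $N_A:=|Q[r]\cap A|$, then
$\E e^{\theta(N_A-\E N_A)}\le e^{r|Q|\theta^2}$ for $0\le\theta\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $Q'$ is an ideal, the density of $T^Q|_{Q'}$ on $\O(Q')$ is proportional to
the volume of the set of extensions to $Q$, which is a decreasing function. By
FKG, $T^Q|_{Q'}$ is stochastically smaller than $T^{Q'}$, and stochastic order
is realized by a coupling~\cite{Str}. The other half of~(1) is dual.

For fixed diagrams $\Lambda'\subseteq\Lambda$, part~(1) gives a coupling with
$\Lambda'[r]\subseteq\Lambda[r]$, and the difference has expected size
$r|\Lambda\setminus\Lambda'|$. Comparing two arbitrary diagrams with their
intersection, and then averaging, proves~(2).

By FKG and Jensen's inequality,
\[
 \E e^{\theta(N_Q-\E N_Q)}\ge
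 \E e^{\theta(N_A-\E N_A)}\;\E e^{\theta(N_{Q\setminus A}-\E N_{Q\setminus A})}
 \ge\E e^{\theta(N_A-\E N_A)}.
\]
As $N_Q$ is binomial, the left side is at most
$\exp(r|Q|(e^\theta-1-\theta))$. This proves~(3).
\end{proof}

We need one enumerative fact, due to D.~Bhatia, M.~Prasad, and
D.~Arora~\cite{BPA}: for $d\ge2$,
\begin{equation}
\label{eq:count}
 \#\{\text{diagrams in $\N^d$ with at most $n$ cells}\}\le\exp(Cn^{1-1/d}).
\end{equation}
It implies that $\Lambda[r]$ is nearly deterministic.

\begin{lemma}
\label{lem:conc}
Let $d\ge2$, $t=r|\Lambda|$, and $p(x)=\P(x\in\Lambda[r])$. Then
$\sum_xp(x)(1-p(x))\le Ct^{1-1/(2d)}$.
\end{lemma}

\begin{proof}
The sum is at most $t$, so assume $t\ge1$. Put
$\pi(\nu)=\P(\Lambda[r]=\nu)$. On the event $\Lambda[r]=\nu$ we have
$N_\nu=|\nu|$, so Lemma~\ref{lem:fkg}(3) gives
\[
 \theta\sum_{x\in\nu}(1-p(x))\le t\theta^2-\log\pi(\nu).
\]
Average this with weights $\pi(\nu)$. The left side becomes
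$\theta\sum_xp(x)(1-p(x))$, and the last term becomes the entropy of $\pi$.
By~\eqref{eq:count}, the sum $\sum_\nu\exp(-C|\nu|^{1-1/d})$ converges for
large $C$. So the entropy is at most
$C\,\E|\Lambda[r]|^{1-1/d}+C\le2Ct^{1-1/d}$. Take $\theta=t^{-1/(2d)}$.
\end{proof}

\section{Slices}
\label{sec:slices}

In this section, we let $d\ge2$ and show that slicing a diagram almost commutes
with the operation $\Lambda\mapsto\Lambda[r]$. The \defn{slices} of $\Lambda$
are the diagrams $\Lambda_j:=\{y\in\N^{d-1}\mid(y,j)\in\Lambda\}$. For an
integer $a\ge1$, put
\[
 D_a(\Lambda,r):=\sum_{j<a}\dist\bigl((\Lambda[r])_j,\ (\Lambda_j)[r]\bigr),
 \qquad \beta:=\frac1{4d}.
\]

\begin{theorem}
\label{thm:slices}
With $t=r|\Lambda|$, we have $D_a(\Lambda,r)\le Ca^\beta t^{1-\beta/d}$.
\end{theorem}

The bound does not involve $|\Lambda|$ except through $t$, and it is $o(t)$
whenever $a=o(t^{1/d})$. We first estimate the cost of stacking independent
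slices.

\begin{lemma}
\label{lem:stack}
Let $|\Lambda|=n$ and $1\le K\le2n^{1/d}$. For $j<K$, let
$Q_j=\Lambda_j\setminus\Lambda_K$, and let $T_j$ be independent uniform points of
$\O(Q_j)$. The event $\mathcal A$ that $T_j\le T_{j+1}$ on $Q_{j+1}$ for all
$j<K-1$ satisfies
\[
 \P(\mathcal A)\ge\exp\bigl(-Cn\,(K/n^{1/d})^{1/d}\bigr).
\]
\end{lemma}

\begin{proof}
Put $m=\lceil n^{1/d}\rceil$, and let $\pi_j$ be the law of the increasing map
$f_j=\lceil mT_j\rceil$. After extending $f_j$ by $1$ on $\Lambda_K$, we encode
it by the diagram $\{(y,l)\mid y\in\Lambda_j,\ 0\le l\le m-f_j(y)\}$.
By~\eqref{eq:count} and concavity, the entropies of the $\pi_j$ sum to at most
\[
 L:=C\sum_{j<K}(m|\Lambda_j|)^{1-1/d}\le CK^{1/d}(mn)^{1-1/d}
 \le 2Cn\,(K/n^{1/d})^{1/d}.
\]
Since $Q_{j+1}$ is an ideal of $Q_j$, Lemma~\ref{lem:fkg}(1) gives a coupling of
the $\pi_j$ in which $f_j\le f_{j+1}$ on $Q_{j+1}$ for all $j$. In this coupling,
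$-\sum_j\log\pi_j(f_j)$ has mean at most $L$. We may therefore fix such an
ordered tuple $(f_j)$ with $\prod_j\pi_j(f_j)\ge e^{-L}$.

If $\lceil mT_j\rceil=f_j$ for all $j$, then
$mT_j+j\le f_{j+1}+j\le mT_{j+1}+j+1$. So the map
$T_j\mapsto(mT_j+j)/(m+K)$ sends this set of tuples into $\mathcal A$. Its
Jacobian is at least $e^{-nK/m}$, and hence
$\P(\mathcal A)\ge e^{-L-nK/m}$.
\end{proof}

\begin{lemma}
\label{lem:onestep}
For every $r$, we have $D_a(\Lambda,r)\le Ca^\beta|\Lambda|^{1-\beta/d}$.
\end{lemma}

\begin{proof}
Put $n=|\Lambda|$ and $\eta=a/n^{1/d}$. We must show that
$D_a\le Cn\eta^\beta$, and we may assume $\eta\le1$ because $D_a\le2n$. Take
$K=\lceil\eta^{1/2}n^{1/d}\rceil\ge a$ in Lemma~\ref{lem:stack}. Then
\[
 a|\Lambda_K|\le an/K\le n\eta^{1/2},\qquad
 \P(\mathcal A)\ge\exp(-Cn\eta^{2\beta}).
\]
On the ideal $J=\{(y,j)\in\Lambda\mid j<a\}$, define
\[
 p(y,j)=\P((y,j)\in\Lambda[r]),\qquad p'(y,j)=\P(y\in(\Lambda_j)[r]).
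\]

The poset $Q=\Lambda\setminus(\Lambda_K\times\N)$ is the complement of an ideal
of $\Lambda$, and $T^Q$ has the law of $(T_j)_{j<K}$ conditioned on
$\mathcal A$. Let $A=\{p>p'\}$, and let $N$ count the cells
$(y,j)\in A\cap Q$ with $T_j(y)\le r$. By Lemma~\ref{lem:fkg}(1),
\[
 \sum_Ap\le a|\Lambda_K|+\E(N\mid\mathcal A).
\]
Apply Lemma~\ref{lem:fkg}(3) to the disjoint union of the $Q_j$, with
$\theta=\eta^\beta$. Together with Jensen's inequality, it gives
\[
 \E(N\mid\mathcal A)-\E N\le n\theta-\theta^{-1}\log\P(\mathcal A)
 \le Cn\eta^\beta.
\]
For fixed $j$, the numbers $\P(T_j(y)\le r)-p'(y,j)$ with $y\in Q_j$ are
nonnegative by Lemma~\ref{lem:fkg}(1). Their sum is at most
$r|Q_j|-(r|\Lambda_j|-|\Lambda_K|)\le|\Lambda_K|$. Thus
$\E N\le\sum_Ap'+a|\Lambda_K|$, and the three estimates give
$\sum_A(p-p')\le Cn\eta^\beta$.

The sliding path controls the opposite sign. Corollary~\ref{cor:path} says that
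$\sum_Jp\ge r|J|=\sum_Jp'$, so $\sum_J|p-p'|\le2\sum_A(p-p')$. Using independent
couplings, we conclude that
\[
 D_a\le\sum_J(p+p'-2pp')\le\sum_J|p-p'|+2\sum_Jp(1-p).
\]
By Lemma~\ref{lem:conc}, the last sum is at most
$Cn^{1-1/(2d)}\le Cn\eta^{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:slices}]
Let $n=|\Lambda|$, and choose $1=r_0>\cdots>r_l=r$ with $r_i=2^{-i}$ for $i<l$
and $r_l\ge2^{-l}$. Put $\rho=r_{i+1}/r_i$. Comparing both terms of
$D_a(\Lambda,r_{i+1})$ with $((\Lambda[r_i])_j)[\rho]$, and using
Lemma~\ref{lem:fkg}(2), we find
\[
 D_a(\Lambda,r_{i+1})\le\E D_a(\Lambda[r_i],\rho)+\rho D_a(\Lambda,r_i).
\]
Lemma~\ref{lem:onestep} and Jensen's inequality now give
\[
 \frac{D_a(\Lambda,r_{i+1})}{r_{i+1}n}\le\frac{D_a(\Lambda,r_i)}{r_in}
 +Ca^\beta(r_in)^{-\beta/d}.
\]
Since $D_a(\Lambda,1)=0$, summing the geometric series finishes the proof.
\end{proof}

\section{Surface tension}
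\label{sec:tension}

In this section, we estimate the volume of the set of increasing functions near
a given one, and we define the limit shapes. For a finite set $G\subset\N^d$ and
an increasing $g\colon G\to\R$, let $V(G,g,\kappa)$ be the volume of the set of
increasing $f\colon G\to\R$ with $|f-g|\le\kappa$. We write $|x|=\sum_ix_i$ and
$\one=(1,\ldots,1)$.

\begin{lemma}
\label{lem:fill}
If $G'\subseteq G\subseteq[0,R]^d$ and $\eps>0$, then
\[
 V\bigl(G,g,\kappa+\eps(dR+1)\bigr)\ge\eps^{|G\setminus G'|}\,V(G',g,\kappa).
\]
\end{lemma}

\begin{proof}
Extend $f$ from $G'$ to $G$ by letting $\hat f(x)$ be the maximum of
$g(x)-\kappa$ and the values $f(y)$ with $y\le x$. Then $\hat f$ is increasing
and $|\hat f-g|\le\kappa$. Add $\eps(|x|+w_x)$ to $\hat f(x)$, where $w_x=0$ on
$G'$ and $w_x\in[0,1]$ is arbitrary elsewhere. The result is still increasing,
and Fubini's theorem gives the bound.
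\end{proof}

For $q\in[0,\infty)^d$, put
$V_R(q,\delta):=V(\{0,\ldots,R-1\}^d,\ x\mapsto q\cdot x,\ \delta R)$. Let
$\sigma^+(q,\delta)$ and $\sigma^-(q,\delta)$ be the upper and lower limits of
$R^{-d}\log V_R(q,\delta)$ as $R\to\infty$. Both increase with $\delta$.

\begin{lemma}
\label{lem:H}
As $\delta\to0$, both $\sigma^\pm(q,\delta)$ tend to the same limit
$\log H(q)$. The function $H$ is homogeneous of degree one, superadditive, and
continuous, and $q_{\min}\le H(q)\le e\,q_{\min}$, where $q_{\min}=\min_iq_i$.
\end{lemma}

\begin{proof}
Keeping only the constraints along lines in direction $i$ bounds $V_R$ by a
product of $R^{d-1}$ factors $((q_i+2\delta)R)^R/R!$. Hence
$\sigma^+\le\log(e(q_{\min}+2\delta))$, which settles the case $q_{\min}=0$.
Otherwise, the functions $q\cdot x+q_{\min}w_x$ with $w_x\in[0,1]$ show that
$\sigma^-\ge\log q_{\min}$.

Now place cubes of side $R$ periodically in a much larger cube, separated by
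corridors of width $b=\lceil2\delta R/q_{\min}\rceil$. On each small cube choose
an increasing function within $\delta R$ of $q\cdot x$. The combined function is
increasing, because $q\cdot(y-x)\ge2\delta R$ whenever $x\le y$ lie in different
cubes. With $\theta=(R/(R+b))^d$, Lemma~\ref{lem:fill} gives
\[
 \sigma^-(q,2d\eps)\ge\theta R^{-d}\log V_R(q,\delta)+(1-\theta)\log\eps.
\]
Let $R\to\infty$, then $\delta\to0$, and then $\eps\to0$. This shows that the
two limits agree.

Homogeneity follows by scaling. The Brunn--Minkowski inequality gives
\[
 V_R(q+q',2\delta)^{1/R^d}\ge V_R(q,\delta)^{1/R^d}+V_R(q',\delta)^{1/R^d},
\]
so $H$ is superadditive. Thus $H$ is concave, and so it is continuous in the
open orthant. The upper bound gives continuity on the boundary.
\end{proof}

For $z\in(0,\infty)^d$, define the dual function
\[
 H^\circ(z):=\min\{z\cdot q\mid H(q)\ge1\}.
\]
It is increasing, concave, and homogeneous of degree one, with
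$|z|/e\le H^\circ(z)\le|z|$. Let $v=v_d$ be the constant multiple of
$(H^\circ)^d$ for which $\vol\{v\le s\}=s$ for all $s>0$. The region announced
in the introduction is $\{v\le1\}$.

At almost every $z$, the function $H^\circ$ is differentiable. Every minimizing
$q$ is a supergradient and has $H(q)=1$, so $\nabla H^\circ(z)$ is then the
only minimizer. At such a point,
\begin{equation}
\label{eq:dual}
 \frac{H(q)}{H(\nabla v(z))}\le\frac{z\cdot q}{z\cdot\nabla v(z)}
 \qquad\text{for all }q\in(0,\infty)^d,
\end{equation}
with equality only if $q$ is a multiple of $\nabla v(z)$.

\begin{definition}
\label{def:W}
Let $\alpha$ be a finite measure satisfying~\eqref{eq:simplex}. For $\xi$ with
$S=S(\xi)\ne\emptyset$, put
\[
 W_\xi(t):=\{x\in\N^d\mid x_i=\xi_i\text{ for }i\notin S,\ \
 v_{|S|}(x_S+\one)\le\alpha(\xi)t\},\qquad W_\alpha(t):=\bigcup_\xi W_\xi(t).
\]
\end{definition}

Comparison with volumes gives $|W_\xi(t)|\le\alpha(\xi)t$ and
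$|W_\xi(t)|/t\to\alpha(\xi)$. So $W_\alpha(t)$ is finite, and it is a diagram
by~\eqref{eq:simplex}. Any neighborhood of $\xi$ contains all but $o(t)$ cells
of $W_\xi(t)$. By dominated convergence,
\begin{equation}
\label{eq:Wfreq}
 t^{-1}\sum_{x\in W_\alpha(t)}\delta_x\longrightarrow\alpha .
\end{equation}

An increasing function $g\colon(0,\infty)^d\to\R$ is measurable and almost
everywhere differentiable~\cite{CC}. On a box $B$ where $g$ is bounded,
$H(\nabla g)\le e\,\partial_1g$ is integrable. We may therefore define
\[
 I_B(g):=\int_B\log H(\nabla g)\,dz\in[-\infty,\infty).
\]
Fix $B=[\eta,b]^d$ with $0<\eta<b$, and put $G_R=\N^d\cap RB$. For
$0<\zeta<\eta$, let $\cN_R(g,\zeta)$ be the set of increasing
$f\colon G_R\to\R$ such that
\[
 g(x/R-\zeta\one)-\zeta\le f(x)/R\le g(x/R+\zeta\one)+\zeta\qquad(x\in G_R).
\]

\begin{proposition}
\label{prop:volume}
As $\zeta\to0$, both the upper and the lower limit of
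$R^{-d}\log\vol\cN_R(g,\zeta)$, taken as $R\to\infty$, tend to $I_B(g)$.
\end{proposition}

\begin{proof}
Fix a small $\delta>0$. We cover $B$ by cubes on which $g$ is nearly affine.

\smallskip\noindent\textbf{Upper bound.}
Put $\ell=\max(\log H(\nabla g),-1/\delta)$. Let $z$ be an interior point of $B$
that is a point of differentiability of $g$ and a Lebesgue point of $\ell$.
Choose $\delta_z>0$ with $\sigma^+(\nabla g(z),\delta_z)\le\ell(z)+\delta$. For
every small enough cube $Q$ with center $z$ and side $\rho$, the mean of $\ell$
on $Q$ is within $\delta$ of $\ell(z)$, and $g$ is within $\delta_z\rho/2$ of its
tangent function at $z$ on the doubled cube. By Vitali's theorem, finitely many
disjoint such cubes cover $B$ up to volume $\delta^2$.

For small $\zeta$ and large $R$, the restrictions of $\cN_R(g,\zeta)$ to the
largest lattice cube in $RQ$ form a set of volume at most
$\exp(R^d\vol(Q)(\ell(z)+2\delta))$. The remaining $m\le\delta R^d$ cells lie on
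$O(R^{d-1})$ lines in the first direction, and their values lie in an interval
of length $O(R)$, with constants depending only on $g$ and $B$. The values
increase along each line, so by the multinomial theorem these cells contribute
a factor of at most
\[
 O(R^d)^m/m!\le\exp\bigl(O(\delta\log(1/\delta))R^d\bigr).
\]
The upper limit is therefore at most $\int_B\ell+O(\delta\log(1/\delta))$. This
tends to $I_B(g)$ as $\delta\to0$.

\smallskip\noindent\textbf{Lower bound.}
Fix $\zeta$, and assume $I_B(g)>-\infty$. Then $q=\nabla g(z)$ has
$q_{\min}>0$ almost everywhere. Choose cubes as before, now with
$\ell=\log H(\nabla g)$ and $\delta_z=\delta q_{\min}/4$, and require
$2\delta_z\rho\le\zeta/2$. Let $Q^-$ be the cube concentric with $Q$ of side
$(1-\delta)\rho$. On the largest lattice cube in $RQ^-$, take any increasing $f$
for which $f(x)/R$ is within $\delta_z\rho$ of the tangent function at $x/R$.
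These functions have volume at least $\exp(R^d(\vol(Q^-)\ell(z)-o(1)))$.

If $x/R\in Q^-$ and $z'\in\partial Q$ satisfy $x/R\le z'$, then the tangent
function increases by at least $q_{\min}\delta\rho/2=2\delta_z\rho$ between
them. So $f(x)/R\le g(z')$, and the reverse inequality holds if $z'\le x/R$. A
segment joining comparable points of two different cubes meets both boundaries.
Hence the choices on the various cubes combine to an increasing function, which
is within $\zeta R/2$ of $Rg(x/R)$.

Apply Lemma~\ref{lem:fill}, with $\eps=\zeta/(4db)$, to the remaining
$O(\delta R^d)$ cells. The lower limit is at least
$\sum_Q\vol(Q^-)\ell(z)-O(\delta)|\log\eps|$, which tends to $I_B(g)$ as
$\delta\to0$.
\end{proof}

\section{Limit shapes}
\label{sec:shapes}

In this section, we prove Theorem~\ref{thm:shape} for every subsequential limit
of uniform measures, before knowing that the limit is unique.

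Let $\Lambda^{(n)}$ be diagrams and $N_n\to\infty$ be numbers such that
$N_n^{-1}\sum_{x\in\Lambda^{(n)}}\delta_x$ converges to a finite measure
$\alpha$ on $\Nb^d$, of total mass $|\alpha|$. Then $\alpha$
satisfies~\eqref{eq:simplex}. Indeed, points of $\N^d$ are isolated, and
$\alpha(\xi)$ is the limit as $a\to\infty$ of the masses of the clopen sets
\[
 \{x\mid x_i=\xi_i\text{ for }i\notin S(\xi),\ \ x_i\ge a\text{ for }i\in S(\xi)\}.
\]
The number of cells of a diagram in such a set weakly decreases in the finite
coordinates of $\xi$.

If $\alpha\ne0$, a subsequence of $U_{\Lambda^{(n)}}$ converges to a central
measure. Sample $\bc$ from it, let $T(c_k)$ be the $k$th point of an independent
Poisson process of rate $|\alpha|$, and put $T=\infty$ on unused cells. If
$\alpha=0$, put $T=\infty$ everywhere. We call
$\lambda_t:=\{x\mid T(x)\le t\}$ a \defn{limit process with parameter $\alpha$}.
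Along the subsequence, $\Lambda^{(n)}[t/N_n]$ converges in law to $\lambda_t$.
Given $\lambda_t$, the restriction of $T/t$ to $\lambda_t$ is uniform in
$\O(\lambda_t)$.

\begin{theorem}
\label{thm:process}
Every limit process with parameter $\alpha$ satisfies
$\E|\lambda_t\sd W_\alpha(t)|=o(t)$.
\end{theorem}

We have $\E|\lambda_t|=|\alpha|t$. By~\eqref{eq:Wfreq} and dominated
convergence, it suffices to prove for each $\xi$ that
\begin{equation}
\label{eq:piece}
 \E|W_\xi(t)\setminus\lambda_t|=o(t).
\end{equation}
For $d=1$ this is the law of large numbers. For the rest of the section, let
$d\ge2$ and assume Theorem~\ref{thm:process} in dimension $d-1$. Constants may
now depend on $\alpha$.

\subsection{Cells near the hyperplanes}
Put $\gamma=\alpha(\infty,\ldots,\infty)$.

\begin{lemma}
\label{lem:walls}
Equation~\eqref{eq:piece} holds whenever $\xi$ has a finite coordinate.
Moreover, for each $\eta>0$,
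\[
 \gamma-C\eta^\beta-o(1)\le
 t^{-1}\,\E\#\{x\in\lambda_t\mid\min\nolimits_ix_i\ge\eta t^{1/d}\}
 \le\gamma+o(1).
\]
\end{lemma}

\begin{proof}
Pass to a further subsequence along which, for all $i$ and $j$, the slices
$\Lambda^{(n)}\cap\{x_i=j\}$ define a limit process $\lambda^{ij}$ in dimension
$d-1$. Its parameter is the restriction of $\alpha$ to the clopen set
$\{\xi_i=j\}$. Since $\dist$ is lower semicontinuous under convergence in law,
Theorem~\ref{thm:slices} gives
\begin{equation}
\label{eq:limitslices}
 \sum_{j<a}\dist\bigl(\lambda_t\cap\{x_i=j\},\ \lambda^{ij}_t\bigr)
 \le Ca^\beta t^{1-\beta/d}.
\end{equation}
By induction, $\lambda_t\cap\{x_i=j\}$ differs from
$\bigcup_{\xi_i=j}W_\xi(t)$ by $o(t)$ cells in expectation. This proves the
first claim. The sets $W_\xi(t)$ in question account for
$(|\alpha|-\gamma-o(1))t$ cells of $\lambda_t$, and each of them lies in a fixed
hyperplane. This gives the upper bound.

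For fixed $a$, the same description shows that on average at most
$(|\alpha|-\gamma+o(1))t$ cells of $\lambda_t$ have a coordinate less than $a$.
By~\eqref{eq:limitslices}, applied to the first $\lceil\eta t^{1/d}\rceil$
slices, the expected number with $a\le x_i<\eta t^{1/d}$ is at most
$(\alpha\{a\le\xi_i<\infty\}+C\eta^\beta)t$ for large $t$. Sum over $i$ and let
$a\to\infty$ to obtain the lower bound.
\end{proof}

\subsection{Profiles}
Only $\xi=(\infty,\ldots,\infty)$ remains. We may assume $\gamma>0$, and after
rescaling $N_n$ we may assume $\gamma=1$.

Let $m(x)$ be the least $t$ with $\P(x\in\lambda_t)\ge\frac12$, or $\infty$ if
there is none. Put $\nu_t=\{x\mid m(x)\le t\}$. Lemma~\ref{lem:conc} passes to
the limit by Fatou's lemma, and gives
\begin{equation}
\label{eq:median}
 \E|\lambda_t\sd\nu_t|=o(t).
\end{equation}
Define $u_t(z):=m(\lfloor t^{1/d}z\rfloor)/t$. By Helly's selection theorem, the
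increasing functions $(0,\infty)^d\to[0,\infty]$, taken up to null sets, form a
compact metrizable space under local convergence in measure. A \defn{profile} is
a limit point of $u_t$ as $t\to\infty$. The set of profiles is closed, and it is
invariant under the rescalings
\begin{equation}
\label{eq:rescale}
 u(z)\longmapsto u(\rho^{1/d}z)/\rho\qquad(\rho>0),
\end{equation}
which send $u_t$ to $u_{\rho t}$. We will show that $v$ is the only profile.

\begin{lemma}
\label{lem:mass}
Every profile $u$ satisfies $\vol\{u\le s\}=s$ for all $s>0$, and
$z_1\cdots z_d\le u(z)<\infty$.
\end{lemma}

\begin{proof}
The set $\{u_t\le s\}$ is a rescaled copy of $\nu_{st}$. It is a down-set of
bounded volume, so its part in $K=\{\min_iz_i\ge\eta s^{1/d}\}$ stays in a
bounded region. By Lemma~\ref{lem:walls} and~\eqref{eq:median},
\[
 \vol(\{u<s\}\cap K)\le s,\qquad\vol(\{u\le s\}\cap K)\ge(1-C\eta^\beta)s.
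\]
Letting $\eta\to0$ and varying $s$ proves the first claim. For a fixed small
$\eta$, the set $\{u\le s\}$ meets $K$ for every $s$, so $u$ is finite. Finally,
the box below $z$ lies in $\{u\le u(z)\}$.
\end{proof}

The next lemma says that lowering a profile cannot increase its entropy.

\begin{lemma}
\label{lem:lower}
Let $u$ be a profile, and let $g$ be increasing with
$c\,z_1\cdots z_d\le g(z)\le u(z)$ for some $c>0$. Then
$I_{(0,b)^d}(g)\le I_{(0,b)^d}(u)$ for every $b>0$. In particular,
$\log H(\nabla u)$ is integrable on bounded sets.
\end{lemma}

\begin{proof}
Assume that the left side is finite. Fix $B=[\eta,b]^d$ and $0<\eps<\frac12$,
and put
\[
 g_\eps(z)=(1-\eps)g((1-\eps)z),\qquad L=u((b+1)\one)+1,\qquad
 \theta=\frac{c\,(\eta/4)^d}{4L}<1.
\]
If $\zeta$ is small, then all $f'\in\cN_R(g_\eps,\zeta)$ and
$f\in\cN_R(u,\zeta)$ satisfy
\begin{equation}
\label{eq:sandwich}
 \theta LR\le f'\le f\le LR\qquad\text{on }G_R.
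\end{equation}

Let $t\to\infty$ along a sequence with $u_t\to u$, and put $R=t^{1/d}$ and
$f=RT/t$. By~\eqref{eq:median}, the random function $f(\lfloor Rz\rfloor)/R$
converges to $u$ locally in measure, in probability. Call $f$ \defn{good} if its
restriction to $G_R$ lies in $\cN_R(u,\zeta)$. If $f$ is not good, then by
monotonicity the two functions differ by more than $\zeta$ on a cube of side
$\zeta$ near $B$. So $f$ is good with probability tending to one.

We can thus choose a diagram $\Lambda\supseteq G_R$ such that $f$ is good with
probability at least $\frac12$ given $\lambda_{Lt}=\Lambda$. Under this
conditioning, $f|_\Lambda$ is uniform in $\mathcal P=LR\cdot\O(\Lambda)$. Let
$Y$ be the projection of the good part of $\mathcal P$ onto the coordinates in
$\Lambda\setminus G_R$. Then
\[
 \tfrac12\vol\mathcal P\le\vol Y\cdot\vol\cN_R(u,\zeta).
\]

The set $G_0=(\N^d\cap[0,bR]^d)\setminus G_R$ is an ideal of $\Lambda$, and so
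is $G_0\cup G_R$. Take a point of $Y$, multiply its coordinates in $G_0$ by
$\theta$, and fill $G_R$ with any $f'\in\cN_R(g_\eps,\zeta)$.
By~\eqref{eq:sandwich}, the result lies in $\mathcal P$. Hence
\[
 \vol\mathcal P\ge\theta^{|G_0|}\vol Y\cdot\vol\cN_R(g_\eps,\zeta).
\]
Comparing the two bounds and using Proposition~\ref{prop:volume}, we obtain
\[
 I_B(g_\eps)+d\eta b^{d-1}\log\theta\le I_B(u).
\]
Let $\eps\to0$, so that $I_B(g_\eps)\to I_B(g)$ by a change of variables. Then
let $\eta\to0$, noting that $\eta\log\theta\to0$. For the last claim, take
$g(z)=z_1\cdots z_d$.
\end{proof}

\subsection{Overlap with the limit shape}
For a profile $u$, define the \defn{overlap}
\[
 M(a,s):=\vol\{u\le a,\ v\le s\}.
\]
It is Lipschitz, and $0\le M\le\min(a,s)$. The macroscopic form of
Proposition~\ref{prop:path}, for the ideal $\{v\le s\}$, is that $M$ is concave
in $a$. We now show that concavity persists when this ideal grows in proportion
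to time.

At almost every $z$, put
\[
 h:=\frac{H(\nabla u)}{H(\nabla v)},\qquad
 u':=\frac{z\cdot\nabla u}{z\cdot\nabla v}.
\]
Thus $u'$ is the derivative of $u$ with respect to $v$ along the ray through
$z$. By Lemma~\ref{lem:lower} and~\eqref{eq:dual}, we have $0<h\le u'$.

\begin{lemma}
\label{lem:master}
For every smooth $\varphi\ge0$ with compact support in $(0,\infty)^2$,
\begin{equation}
\label{eq:master}
 \int\varphi(u,v)\Bigl(\frac{(u-vh)^2}{h}+v^2(u'-h)\Bigr)dz\le
 -\bigl\langle a^2M_{aa}+2asM_{as}+s^2M_{ss},\ \varphi\bigr\rangle,
\end{equation}
where the derivatives of $M$ are distributions.
\end{lemma}

\begin{proof}
Put
\[
 \Phi(a,s)=\int_s^\infty a^2\varphi(a,y)\,dy,\qquad
 \Psi(a,s)=\int_a^\infty s^2\varphi(y,s)\,dy.
\]
Inside integrals over $z$, we evaluate $\varphi$, $\Phi$, $\Psi$ and their
partial derivatives at $(u(z),v(z))$. Fubini's theorem gives
\begin{equation}
\label{eq:fubini}
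\begin{gathered}
 \int\Phi_a\,dz=-\langle a^2M_{aa},\varphi\rangle,\qquad
 \int\Psi_s\,dz=-\langle s^2M_{ss},\varphi\rangle,\\
 \int uv\varphi\,dz=\langle asM_{as},\varphi\rangle.
\end{gathered}
\end{equation}

For small $\eps>0$, the function $a-\eps\Phi(a,s)$ increases in both variables.
So $g=u-\eps\Phi(u,v)$ is increasing. It lies between $u/2$ and $u$, and it
equals $u$ outside a bounded set. By superadditivity,
\[
 H(\nabla g)\ge H(\nabla u)\bigl(1-\eps\Phi_a+\eps u^2\varphi/h\bigr).
\]
Lemma~\ref{lem:lower} therefore gives
$\int\eps^{-1}\log(1-\eps\Phi_a+\eps u^2\varphi/h)\,dz\le0$. The integrands are
uniformly bounded below and vanish outside a fixed bounded set. By Fatou's
lemma,
\begin{equation}
\label{eq:first}
 \int\frac{u^2\varphi}{h}\,dz\le\int\Phi_a\,dz.
\end{equation}

Next write $z=s^{1/d}\omega$ with $v(\omega)=1$. Then
$dz=ds\,\kappa(d\omega)$ for a probability measure $\kappa$. Along each ray,
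$\Psi(u,s)$ vanishes for small and for large $s$. Since $\Psi_a\le0$ and
$\Psi_s$ is bounded, $As-\Psi(u,s)$ is increasing in $s$ for a large constant
$A$. The derivative of an increasing function integrates to at most its
increment, so $\int(s^2\varphi u'-\Psi_s)\,ds\le0$. Integration over $\omega$
gives
\begin{equation}
\label{eq:second}
 \int v^2\varphi u'\,dz\le\int\Psi_s\,dz.
\end{equation}
Add~\eqref{eq:first} and~\eqref{eq:second}, subtract $2\int uv\varphi\,dz$, and
use~\eqref{eq:fubini}.
\end{proof}

\begin{lemma}
\label{lem:rigid}
If the overlap of a profile $u$ is homogeneous of degree one, then $u=v$.
\end{lemma}

\begin{proof}
The right side of~\eqref{eq:master} vanishes, so $h=u'=u/v$ almost everywhere.
The equality case of~\eqref{eq:dual} then gives $\nabla\log u=\nabla\log v$
almost everywhere. We must still exclude jumps and singular growth of $u$.

Along almost every ray, $\log u$ is increasing in $s=v$, with derivative $1/s$
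almost everywhere. So $u/v$ is increasing along these rays. Homogeneity of $M$
implies that $\int_{\{v\le s\}}\arctan(u/v)\,dz$ is linear in $s$. Hence $u/v$
is constant along almost every ray.

If $z$ lies on such a ray and $\rho^{-1}z\le z'\le\rho z$, then monotonicity
gives $\rho^{-d}\le u(z')/u(z)\le\rho^d$. These points $z$ are dense, so
$\log u$ is locally Lipschitz. The same is true of $\log v$. Thus $u/v$ is
constant, and the constant is one by Lemma~\ref{lem:mass}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:process}]
Let $u$ be any profile. The left side of~\eqref{eq:master} is nonnegative, and
the operator on the right is $\rho^2\partial_\rho^2$ in polar coordinates. So
$\rho\mapsto M(\rho a,\rho s)$ is concave. It vanishes at zero, and therefore
$M(\rho a,\rho s)/\rho$ decreases, as $\rho\to\infty$, to a function
$M_\infty(a,s)$ that is homogeneous of degree one.

Now $M(\rho a,\rho s)/\rho$ is the overlap of the rescaled
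profile~\eqref{eq:rescale}. A subsequence of these converges to a profile, whose
level sets are null by Lemma~\ref{lem:mass}, and whose overlap is therefore
$M_\infty$. Lemma~\ref{lem:rigid} gives $M_\infty(a,s)=\min(a,s)$. Consequently
\[
 a=M_\infty(a,a)\le M(a,a)\le a\qquad\text{for all }a>0.
\]
Hence $\{u\le a\}$ and $\{v\le a\}$ agree up to a null set, and $u=v$.

By compactness, $u_t\to v$. For $\xi=(\infty,\ldots,\infty)$, this gives
$|W_\xi(t)\setminus\nu_t|=o(t)$, and~\eqref{eq:piece} follows
from~\eqref{eq:median}. Together with Lemma~\ref{lem:walls}, this completes the
induction.
\end{proof}

\section{Central measures}
\label{sec:classification}

In this section, we deduce the theorems of the introduction. The passage from
finite diagrams to ergodic measures is the ergodic method of~\cite{VK81}.

\begin{proposition}
\label{prop:unique}
For each $\alpha\in\Theta_d$, there is a central measure $\P_\alpha$ such that
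$U_{\Lambda_n}\to\P_\alpha$ whenever $|\Lambda_n|\to\infty$ and
$\emp(\Lambda_n)\to\alpha$.
\end{proposition}

\begin{proof}
Such sequences exist by~\eqref{eq:Wfreq}. By compactness, it suffices to show
that any two limit processes $\lambda$ and $\lambda'$ with parameter $\alpha$
come from the same central measure. The diagram $\lambda_1$ has the law of
$\lambda_t[1/t]$. By Lemma~\ref{lem:fkg}(2) and Theorem~\ref{thm:process},
\[
 \dist(\lambda_1,\lambda'_1)\le t^{-1}\dist(\lambda_t,\lambda'_t)
 \longrightarrow0.
\]
So $\lambda_1$ and $\lambda'_1$ have the same law. Conditioning on
$|\lambda_1|=k$ recovers the law of $\sh_k$, and these laws determine a central
measure.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:shape}]
The diagrams $\sh_k$ and $\lambda_k$ are nested, and $|\lambda_k|$ is Poisson
with mean $k$. So $\E|\sh_k\sd\lambda_k|\le\sqrt k$, and
Theorem~\ref{thm:process} applies.
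\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:shape} and~\eqref{eq:Wfreq}, we have
$\emp(\sh_k)\to\alpha$ in probability under $\P_\alpha$. Hence
$\alpha\mapsto\P_\alpha$ is injective. If $|\Lambda_n|\to\infty$, then every
limit point of $\emp(\Lambda_n)$ lies in $\Theta_d$. So $U_{\Lambda_n}$
converges if and only if $\emp(\Lambda_n)$ does, and~(1) follows.

Let $\P$ be any central measure. The $U_{\sh_n}$-probability of a fixed initial
segment is its conditional probability given $\sh_n,\sh_{n+1},\ldots$. By the
backward martingale theorem, $U_{\sh_n}$ converges almost surely. Therefore
$\emp(\sh_n)$ converges almost surely to a random $A\in\Theta_d$, and
\begin{equation}
\label{eq:mixture}
 \P=\E\,\P_A .
\end{equation}
If $\P=\P_\alpha$, then $A=\alpha$ almost surely, which is~(2). A central
measure that is absolutely continuous with respect to $\P_\alpha$ also has
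$A=\alpha$, and so equals $\P_\alpha$. Thus $\P_\alpha$ is ergodic. Conversely,
if $A$ is not almost surely constant, then splitting its range
in~\eqref{eq:mixture} writes $\P$ as a mixture of two mutually singular central
measures. So every ergodic measure is some $\P_\alpha$.

The set $\Theta_d$ consists of all limit points of $\emp(\Lambda)$ as
$|\Lambda|\to\infty$, so it is compact. Suppose that $\alpha_n\to\alpha$. Choose
$\Lambda_n$ with at least $n$ cells so that $\emp(\Lambda_n)$ is within $1/n$ of
$\alpha_n$ and $U_{\Lambda_n}$ is within $1/n$ of $\P_{\alpha_n}$, in fixed
compatible metrics. Then~(1) gives $\P_{\alpha_n}\to\P_\alpha$. Our bijection is
thus continuous on a compact space, and hence is a homeomorphism.

Finally, by Proposition~\ref{prop:path}, $\E\emp(\sh_k)$ is the average of the
laws of $X_1,\ldots,X_k$. It converges both to $\alpha$ and to the law of
$X_\infty$, which proves~(3).
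\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:plancherel}]
Let $\alpha_0$ be the point mass at $(\infty,\ldots,\infty)$. The condition on
hyperplanes says that $A=\alpha_0$ almost surely. By~\eqref{eq:mixture} and
Theorem~\ref{thm:main}(2), it holds exactly for $\P_{\alpha_0}$. Growing cubes
have $\emp\to\alpha_0$, so Theorem~\ref{thm:main}(1) applies to them.

By Proposition~\ref{prop:path}, the expected number of $J$-descents is the
probability that the sliding path leaves $J$. This equals one for all nonempty
proper $J$ if and only if $X_\infty=(\infty,\ldots,\infty)$ almost surely. The
law of $X_\infty$ is $\E A$, so this condition again says that $A=\alpha_0$
almost surely.
\end{proof}

\begin{remark}
In the plane, the Plancherel sliding path has a random asymptotic
direction~\cite{RS}. The role of rays in Lemma~\ref{lem:master} suggests that
the same is true for every $d$, with the direction distributed according to
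$\kappa$. We have not proved this.
\end{remark}

\begin{thebibliography}{STWW17}

\bibitem[BL12]{BL} G.~Brightwell and M.~Luczak. Order-invariant measures on
fixed causal sets. \emph{Combin. Probab. Comput.} 21, 2012.

\bibitem[BPA97]{BPA} D.~P. Bhatia, M.~A. Prasad, and D.~Arora. Asymptotic
results for the number of multidimensional partitions of an integer and directed
compact lattice animals. \emph{J. Phys. A} 30, 1997.

\bibitem[CC87]{CC} Y.~Chabrillac and J.-P. Crouzeix. Continuity and
differentiability properties of monotone real functions of several real
variables. \emph{Math. Programming Stud.} 30, 1987.

\bibitem[CKP01]{CKP} H.~Cohn, R.~Kenyon, and J.~Propp. A variational principle
for domino tilings. \emph{J. Amer. Math. Soc.} 14, 2001.

\bibitem[DS87]{DS} J.~I. D\'iaz and J.~E. Sa\'a. Existence et unicit\'e de
solutions positives pour certaines \'equations elliptiques quasilin\'eaires.
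\emph{C. R. Acad. Sci. Paris} 305, 1987.

\bibitem[DV17]{DV} V.~Duzhin and N.~Vasilyev. Modeling of an asymptotically
central Markov process on 3D Young graph. \emph{Math. Comput. Sci.} 11, 2017.

\bibitem[EHS89]{EHS} P.~Edelman, T.~Hibi, and R.~P. Stanley. A recurrence for
linear extensions. \emph{Order} 6, 1989.

\bibitem[KR80]{KR} S.~Karlin and Y.~Rinott. Classes of orderings of measures and
related correlation inequalities I. \emph{J. Multivariate Anal.} 10, 1980.

\bibitem[LS77]{LS} B.~F. Logan and L.~A. Shepp. A variational problem for random
Young tableaux. \emph{Adv. Math.} 26, 1977.

\bibitem[R\'S15]{RS} D.~Romik and P.~\'Sniady. Jeu de taquin dynamics on
infinite Young tableaux and second class particles. \emph{Ann. Probab.} 43,
2015.

\bibitem[She80]{Shep} L.~A. Shepp. The FKG inequality and some monotonicity
properties of partial orders. \emph{SIAM J. Algebraic Discrete Methods} 1, 1980.

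\bibitem[She05]{Shef} S.~Sheffield. Random surfaces. \emph{Ast\'erisque} 304,
2005.

\bibitem[Shl01]{Shl} S.~Shlosman. The Wulff construction in statistical
mechanics and combinatorics. \emph{Russian Math. Surveys} 56, 2001.

\bibitem[\'Sni14]{Sni} P.~\'Sniady. Robinson--Schensted--Knuth algorithm, jeu de
taquin, and Kerov--Vershik measures on infinite tableaux. \emph{SIAM J. Discrete
Math.} 28, 2014.

\bibitem[Sta86]{Sta} R.~P. Stanley. Two poset polytopes. \emph{Discrete Comput.
Geom.} 1, 1986.

\bibitem[Str65]{Str} V.~Strassen. The existence of probability measures with
given marginals. \emph{Ann. Math. Statist.} 36, 1965.

\bibitem[STWW15]{STWW} A.~Schilling, N.~M. Thi\'ery, G.~White, and N.~Williams.
Braid moves in commutation classes of the symmetric group. arXiv:1507.00656,
2015.

\bibitem[Sun18]{Sun} W.~Sun. Dimer model, bead model and standard Young
tableaux: finite cases and limit shapes. Preprint, 2018.

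\bibitem[Tho64]{Tho} E.~Thoma. Die unzerlegbaren, positiv-definiten
Klassenfunktionen der abz\"ahlbar unendlichen, symmetrischen Gruppe.
\emph{Math. Z.} 85, 1964.

\bibitem[Ver21]{Ver21} A.~M. Vershik. Groups generated by involutions,
numberings of posets, and central measures. \emph{Russian Math. Surveys} 76,
2021.

\bibitem[Ver22]{Ver22} A.~M. Vershik. One-dimensional central measures on
numberings of ordered sets. \emph{Funct. Anal. Appl.} 56, 2022.

\bibitem[VK77]{VK77} A.~M. Vershik and S.~V. Kerov. Asymptotics of the
Plancherel measure of the symmetric group and the limiting form of Young
tableaux. \emph{Soviet Math. Dokl.} 18, 1977.

\bibitem[VK81]{VK81} A.~M. Vershik and S.~V. Kerov. Asymptotic theory of
characters of the symmetric group. \emph{Funct. Anal. Appl.} 15, 1981.

\end{thebibliography}

\end{document}
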